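\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Kbb}{\mathbb{K}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Tbb}{\mathbb{T}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Jcal}{\mathcal{J}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\bfr}{\mathfrak{b}}
\newcommand{\mfr}{\mathfrak{m}}
\newcommand{\Db}{\mathrm{D}^b}
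\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\Pic}{\mathrm{Pic}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}

\title[Rigid Fourier-Mukai partners of rational varieties]{Birationally rigid Fourier-Mukai partners of rational varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using families of Pfaffian and Grassmannian Calabi-Yau threefolds, we study the birational geometry of Fourier-Mukai partners of rational varieties. In every dimension at least five we construct a smooth projective rational variety with a partner whose Mori fibre space structure is birationally unique. The partners that we obtain are not ruled, and they are birationally unbounded.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Let $X$ be a smooth projective complex variety. A \emph{Fourier-Mukai partner} of $X$ is a smooth projective variety $Y$ with $\Db(Y)\cong\Db(X)$. A basic problem is to decide how much of the birational geometry of $X$ is shared by its partners. The case of rational $X$ is of particular interest, because derived categories have long been proposed as a tool for deciding rationality; see the surveys \cite{Kuz16,AB17}. In this paper we ask how far from rational a partner of a rational variety can be.

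In the most familiar cases the partner is again rational. For surfaces this follows from the classification of partners in \cite{BM01,Kaw02}. Bondal and Orlov \cite{BO01} proved that a Fano manifold has no partner other than itself, and Kawamata \cite{Kaw02} proved that all partners of $X$ are birational to $X$ when $-K_X$ is big.

The picture is different for varieties with trivial canonical class. Let $V$ be a vector space of dimension seven, let $G=\Gr(2,V)$, and let $\Pf\subset\Pbb(\Lambda^2V^*)$ be the variety of skew forms of rank at most four. The following equivalence was suggested by work of R{\o}dland \cite{Rod00}.

\begin{thm}\cite{BC09,Kuz06}
Let $L\subset\Lambda^2V^*$ be a general subspace of dimension seven. Then the Calabi-Yau threefolds $G\cap\Pbb(L^\perp)$ and $\Pf\cap\Pbb(L)$ are derived equivalent and not birational.
\end{thm}

When $L$ moves in a pencil, these threefolds sweep out two Fano fourfolds. The one in $G$ is rational. The one in $\Pf$ has degree $14$ in $\Pbb^7$. We let the pencil vary over a rational base $B$, with coefficients given by generic polynomials of degree $d$, and we study the Sarkisov links of the Pfaffian total space. These links come in two kinds. We exclude the nontrivial links of the generic fibre by showing that it has no subvarieties of small degree defined over $\C(B)$. A link of the other kind would place a varying family of fibres inside one variety from a bounded list, and this is impossible for large $d$. The outcome is our main result.

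\begin{thm}\label{Main}
For every $n\geq5$ there is an integer $d_n\geq 1$ with the following property. For each $d\geq d_n$ there are smooth projective complex varieties $X_d$ and $Y_d$ of dimension $n$, and a morphism from $Y_d$ onto a rational variety $B$ of dimension $n-4$, such that
\begin{enumerate}
\item $\Db(X_d)\cong\Db(Y_d)$,
\item $X_d$ is rational,
\item the generic fibre of $Y_d\to B$ is birational to a smooth Fano fourfold $F$ over $\C(B)$, and every birational map from $Y_d$ to a Mori fibre space $W\to T$ induces a birational map $B\dashrightarrow T$ and an isomorphism from $F$ to the generic fibre of $W\to T$.
\end{enumerate}
\end{thm}

Property (3) says that $Y_d$ is birational to a birationally superrigid Mori fibre space. It has the following consequences.

\begin{cor}\label{MainCor}
Fix $n\geq5$ and let $d\geq d_n$.
\begin{enumerate}
\item $Y_d$ is not ruled. In particular, it is not rational.
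\item $Y_d$ is not birational to a Fano variety with canonical singularities.
\item No bounded family contains birational models of $Y_d$ for infinitely many $d$.
\end{enumerate}
\end{cor}

Our argument does not cover dimensions three and four, and it does not decide whether $Y_d$ is stably rational. The constant $d_n$ comes from Birkar's boundedness theorem and is not explicit.

Here is the plan of the paper. Section 2 collects the results that we quote. In Section 3 we construct $X_d$ and $Y_d$ and prove parts (1) and (2) of Theorem~\ref{Main}. Section 4 restricts the surfaces, curves, and points of $F$ that are defined over $\C(B)$. In Section 5 we use these restrictions to prove that $F$ is birationally superrigid over $\C(B)$. Section 6 treats the remaining links and proves part (3) and Corollary~\ref{MainCor}.

\subsection*{Relations to previous work}
Several properties are known not to pass to Fourier-Mukai partners, among them simple connectedness \cite{Sch12} and the existence of a rational point \cite{AAFH21}. Two recent preprints disprove conjectural categorical criteria for rationality: \cite{Ope26} gives irrational cubic fourfolds whose Kuznetsov component is the derived category of a K3 surface, and \cite{Exc26} gives stably irrational varieties with full exceptional collections. Those statements are about semiorthogonal components, while Theorem~\ref{Main} is about the whole derived category.

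Our derived equivalence is an instance of Kuznetsov's homological projective duality \cite{Kuz06,Kuz07}. The rationality of the Grassmannian fourfold over $\C$ is known. It is closely related to the rationality of Pfaffian cubics \cite{BD85}, and a general statement is in \cite{BCV26}. We include a proof because we need it over a function field.

Section 5 uses the method of maximal singularities of Iskovskikh and Manin, in the form developed by Pukhlikov and Corti \cite{Puk13,Cor00}. The use of tangent hyperplanes is due to Pukhlikov. The idea of combining Nadel vanishing on a hyperplane section with a count of lattice points is due to Zhuang \cite{Zhu20}. The symmetry of order seven in Section 4 appears in \cite{Rod00}, and specializing rational points to fixed points is the fixed point method of \cite{RY00}.

Sarkisov and Pukhlikov proved that many sufficiently twisted Fano fibrations are birationally rigid; see \cite{Puk13}. We avoid an analysis of the singular fibres by following Blanc, Lamy, and Zimmermann \cite{BLZ21}, who used Birkar's theorem \cite{Bir21} to control links over bases of small dimension.

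\subsection*{Notation and convention}
All fields have characteristic zero. The space $V$ is defined over $\Q$, and $\Pbb(-)$ parametrizes lines. We write $H$ for the hyperplane class and $\Tbb_p$ for the embedded projective tangent space at a smooth point $p$. Transcendence degrees are taken over $\Q$.

If $k$ is a field, then a \emph{$k$-curve} or \emph{$k$-surface} is a nonempty reduced closed subscheme of pure dimension one or two that is defined over $k$. It may be geometrically reducible.

A \emph{Mori fibre space} is a morphism $W\to T$ of normal projective varieties, with connected fibres of positive dimension and relative Picard number one, such that $W$ is $\Q$-factorial and terminal and $-K_W$ is relatively ample.

\section{Preliminaries}
\subsection{Pfaffian varieties}\label{pre-pf}
The variety $\Pf$ has codimension three in $\Pbb^{20}$. It is smooth away from the forms of rank two, which have codimension ten in $\Pbb^{20}$. Let $\A$ be the $168$-dimensional affine space of skew matrices
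\[
M(y)=y_0\omega_0+\dots+y_7\omega_7,\qquad \omega_i\in\Lambda^2V^*.
\]
For $M\in\A$, let $P_M\subset\Pbb^7$ be the scheme defined by the seven cubic Pfaffians of $M(y)$. Let $\A^\circ\subset\A$ be the dense open set where $M(y)$ has rank at least four for all $y\neq0$ and $P_M$ is a smooth fourfold. For $M\in\A^\circ$ we have the minimal free resolution \cite{BE77}
\begin{equation}\label{BE}
0\to\Ocal(-7)\to\Ocal(-4)^{7}\xrightarrow{M}\Ocal(-3)^{7}\to\Ocal\to\Ocal_{P_M}\to0.
\end{equation}
Hence $P_M$ has degree $14$ and is embedded by its complete anticanonical system. A smooth hyperplane section $\Pi$ spans $\Pbb^6$ and satisfies
\[
K_\Pi=0,\qquad \chi(\Ocal_\Pi(1))=7,\qquad h^0(\Ocal_\Pi(2))=28.
\]
A general $P_M$ is a hyperplane section of a smooth fivefold in $\Pbb^8$. Therefore $\Pic(P_M)=\Z\cdot H$ by the theorems of Barth-Larsen and Lefschetz \cite[Chapter 3]{Laz04}.

We need the Pfaffian-Grassmannian equivalence in families.

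\begin{thm}\cite{Kuz06,Kuz07,Per19}\label{HPD}
Let $S$ be a smooth projective complex variety. Let $L\subset\Lambda^2V^*\otimes\Ocal_S$ be a subbundle of rank seven whose fibres contain no form of rank two. Set
\[
X_L=\Pbb_S(L^\perp)\times_{\Pbb(\Lambda^2V)}G\qquad\mbox{and}\qquad Y_L=\Pbb_S(L)\times_{\Pbb(\Lambda^2V^*)}\Pf.
\]
If both are smooth of dimension $\dim S+3$, then $\Db(X_L)\cong\Db(Y_L)$.
\end{thm}

\begin{rem}
By \cite[Theorem 1]{Kuz06} (see also \cite{RS19}), $G$ is homologically projectively dual to a noncommutative resolution of $\Pf$, which is Morita trivial over the smooth locus. The two Lefschetz decompositions have lengths $7$ and $14$. The main theorem of homological projective duality holds for subbundles over a base; see \cite[Theorem 6.27]{Kuz07}, and \cite[Theorem 1.4]{Per19} for noncommutative duals. As $L^\perp$ and $L$ have coranks $7$ and $14$, neither side has any Lefschetz components. This is the statement above.
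\end{rem}

\subsection{Singularities of linear systems}
Let $W$ be a smooth variety over an algebraically closed field. Let $\Mcal$ be a linear system on $W$ with base ideal $\bfr$, and let $\nu>0$. For a divisor $E$ over $W$, let $a(E)$ be its discrepancy and set $b(E)=\ord_E(\bfr)$. An exceptional divisor $E$ is a \emph{maximal singularity} of $(W,\frac1\nu\Mcal)$ if $b(E)>\nu a(E)$, and its centre on $W$ is then a \emph{maximal centre}. The pair is log canonical if $b(E)\leq\nu(a(E)+1)$ for all $E$. The multiplier ideal $\Jcal(\bfr^c)$ consists of the functions $f$ such that
\begin{equation}\label{MultIdeal}
\ord_E(f)\geq\lfloor c\,b(E)\rfloor-a(E)\qquad\mbox{for all }E.
\end{equation}

We use the following facts. In (S1) and (S2), $\Mcal$ has no fixed component and $Z=D_1\cdot D_2$ is the intersection cycle of two general members.
\begin{itemize}
\item[(S1)] Let $e$ be the coefficient in $Z$ of a subvariety $\Sigma$ of codimension two. If $\Sigma$ is a maximal centre, then $e>\nu^2$. If $\Jcal(\bfr^c)$ vanishes on $\Sigma$, then $e\geq4/c^2$. See \cite[Section 3]{Cor00} and \cite{dFEM04}.
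\item[(S2)] If $\dim W\geq3$ and a point $p$ is a maximal centre, then $\mult_pZ>4\nu^2$ \cite[Chapter 2]{Puk13}.
\item[(S3)] If $W$ is projective, $\Mcal\subset|D|$, and $N$ is a divisor with $N-cD$ ample, then $H^1(\Ocal(K_W+N)\otimes\Jcal(\bfr^c))=0$ \cite[Section 9.4]{Laz04}.
\item[(S4)] If $\Pi$ is a general member of a second linear system, then $\Jcal((\bfr\Ocal_\Pi)^c)=\Jcal(\bfr^c)\Ocal_\Pi$ away from the base locus of that system \cite[Section 9.5]{Laz04}.
\item[(S5)] If a point $p$ is a maximal centre and $\Pi\ni p$ is a smooth divisor that is not fixed in $\Mcal$, then $(\Pi,\frac1\nu\Mcal|_\Pi)$ is not log canonical at $p$. This is inversion of adjunction \cite[Theorem 5.50]{KM98}.
\end{itemize}

The next estimate is of the kind used in \cite{Zhu20}.

\begin{lem}\label{Fifteen}
Let $\mathfrak a$ be an ideal of finite colength in the local ring of a smooth threefold. If its log canonical threshold is less than one, then its colength is at least $15$.
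\end{lem}
\begin{proof}
Passing to an initial ideal preserves the colength and does not increase the threshold \cite{dFEM04}, so we may assume that $\mathfrak a$ is monomial. By \cite{How01}, the point $(1,1,1)$ lies outside the Newton polyhedron of $\mathfrak a$. Hence there is a linear form $w$ such that every monomial whose exponent $e$ satisfies $w(e)\leq w(1,1,1)$ lies outside $\mathfrak a$. The set $\{0,1,2\}^3$ consists of $(1,1,1)$ and $13$ pairs $\{e,(2,2,2)-e\}$, so it contains at least $14$ such exponents. At least one of $(3,0,0)$, $(0,3,0)$, and $(0,0,3)$ is another.
\end{proof}

We also recall the Noether-Fano inequality. We give the standard proof to make clear that the field need not be algebraically closed.

\begin{lem}\label{NF}
Let $F$ be a smooth Fano variety over a field $k$ with $\Pic(F)=\Z\cdot K_F$. Suppose that $(F,\frac1\nu\Mcal)$ has no maximal singularity over $\overline k$ whenever $\Mcal\subset|-\nu K_F|$ is defined over $k$ and has no fixed component. Let $W\to T$ be a Mori fibre space over $k$ and let $\varphi:F\dashrightarrow W$ be birational. Then $T$ is a point and $\varphi$ is an isomorphism.
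\end{lem}
\begin{proof}
Choose $r>0$ and the pullback $A$ of an ample divisor on $T$ so that $-rK_W+A$ is very ample. Let $\Mcal\subset|-\nu K_F|$ be the transform of its linear system. Take a common resolution $p:\tilde F\to F$ and $q:\tilde F\to W$, and set $D=q^*(-rK_W+A)$. Then
\[
K_{\tilde F}+\tfrac1\nu D\sim_\Q E_p\qquad\mbox{and}\qquad K_{\tilde F}+\tfrac1rD\sim_\Q\tfrac1rq^*A+E_q.
\]
Here $E_p$ is effective and $p$-exceptional by hypothesis. Since $W$ is terminal, $E_q$ is effective and its components are exactly the $q$-exceptional divisors.

Pushing forward to $F$ and to $W$, we find that the least $c$ for which $K_{\tilde F}+cD$ is pseudo-effective equals both $1/\nu$ and $1/r$. Thus $E_p\sim_\Q\frac1rq^*A+E_q$. It follows that $T$ is a point and $E_p=E_q$, so every $q$-exceptional divisor is $p$-exceptional. The converse also holds, because $F$ and $W$ both have Picard number one. Hence $\varphi$ is an isomorphism in codimension one. It identifies the anticanonical rings, so it is an isomorphism.
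\end{proof}

\subsection{Sarkisov links and boundedness}
We use the Sarkisov program of Hacon and McKernan \cite{HM13} in the following form.

\begin{thm}\cite[Theorem 4.28 and Lemma 3.5]{BLZ21}\label{Sarkisov}
A birational map between complex Mori fibre spaces is a composition of isomorphisms of Mori fibre spaces and of links. For each link from $W\to T$ to $W'\to T'$ there exist
\begin{enumerate}
\item a normal projective variety $R$ and surjective morphisms $T\to R\leftarrow T'$ with connected fibres, such that the link is a map over $R$,
\item a terminal variety $Z$, projective over $R$, with $-K_Z$ nef and big over $R$, and a birational map $Z\dashrightarrow W$ over $R$ whose inverse contracts no divisor.
\end{enumerate}
\end{thm}

We call $R$ the \emph{base} of the link.

\begin{thm}\cite[Corollary 1.2]{Bir21}\label{BAB}
Fix $n$. Consider the complex projective varieties $W$ of dimension at most $n$ that carry a big boundary $\Delta$ such that $(W,\Delta)$ is $\frac12$-log canonical and $K_W+\Delta\sim_\Q0$. These varieties form a bounded family.
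\end{thm}

A bounded family can be defined over a finitely generated field. Hence there is an integer $d_n\geq 1$ such that every variety in Theorem~\ref{BAB} is defined over an algebraically closed subfield of $\C$ of transcendence degree at most $d_n$. This is the constant in Theorem~\ref{Main}.

\section{The derived equivalent pair}\label{Pair}
In this section we construct $X_d$ and $Y_d$. Fix $n\geq5$ and $d\geq1$, and set $m=n-4$. Let $\Kbb=\C(x_1,\dots,x_m)$ and
\[
t=\begin{cases}x_1&\mbox{if }m=1,\\ 1+x_1^{m+1}+\dots+x_m^{m+1}&\mbox{if }m\geq2.\end{cases}
\]
Choose a smooth projective model $B$ of $\Kbb$, defined over $\Q$, on which $t$ is a morphism to $\Pbb^1$. A general fibre of $t$ is a point if $m=1$. Otherwise it is birational to a smooth hypersurface of degree $m+1$ in $\Pbb^m$. In both cases it is irreducible and not uniruled. Since $t$ is an irreducible polynomial, $\Kbb$ has a discrete valuation $v$ with $v(t)=1$.

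Choose $M_0,\dots,M_d\in\A(\C)$ whose $168(d+1)$ coordinates are algebraically independent over $\Q$. Set
\[
M[t]=M_0+tM_1+\dots+t^dM_d=\sum_{i=0}^7y_i\,\omega_i(t)\qquad\mbox{and}\qquad F=P_{M[t]}\subset\Pbb^7_\Kbb.
\]
The coordinates of $M[t]\in\A(\Kbb)$ are again algebraically independent over $\Q$. Thus $F$ is a smooth Fano fourfold over $\Kbb$ with $\Pic(F)=\Z\cdot H$ and $K_F=-H$. \textbf{We keep this notation for the rest of the paper.}

Let $S=B\times\Pbb^1$, with coordinates $s_0,s_1$ on the second factor. Let $L$ be the pullback of $\Ocal(-d,0)^{6}\oplus\Ocal(-d,-1)$ under $t\times\mathrm{id}:S\to\Pbb^1\times\Pbb^1$. After homogenizing in $t$, the seven forms
\[
\omega_0(t),\ \dots,\ \omega_5(t),\ s_0\omega_6(t)+s_1\omega_7(t)
\]
define a map $L\to\Lambda^2V^*\otimes\Ocal_S$.

\begin{prop}\label{Equiv}
This map makes $L$ a subbundle satisfying the hypotheses of Theorem~\ref{HPD}. The schemes $X_d:=X_L$ and $Y_d:=Y_L$ are derived equivalent smooth projective varieties of dimension $n$. The generic fibre of $Y_d\to B$ is birational to $F$.
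\end{prop}
\begin{proof}
Regard $(M_0,\dots,M_d)$ as a variable point of $\A^{d+1}$. For a nonzero vector in a fibre of $L$, evaluation is a surjective linear map $\A^{d+1}\to\Lambda^2V^*$. The bundle $\Pbb_S(L)$ is pulled back from a variety of dimension eight, while the forms of rank at most two have codimension ten. So for generic coefficients every nonzero vector of $L$ maps to a form of rank at least four.

By the same surjectivity, the universal $X_L$ is smooth of codimension seven in $G\times S\times\A^{d+1}$. Likewise the rank four locus of the universal $Y_L$ is smooth of codimension three in $\Pbb_S(L)\times\A^{d+1}$. These families are defined over $\Q$ and our coefficients are generic. By generic smoothness, $X_d$ and $Y_d$ are smooth of dimension $m+4=n$. Theorem~\ref{HPD} now gives the equivalence.

Each fibre of $X_d\to S$ is cut out of the tenfold $G$ by seven hyperplanes, so it is connected. Hence $X_d$ is connected, and so is its partner $Y_d$. Over the generic point of $B$, the bundle $\Pbb_S(L)$ is the blow-up of $\Pbb^7_\Kbb$ along $\{y_6=y_7=0\}$, and $Y_d$ is the preimage of $F$. This preimage is irreducible, hence birational to $F$.
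\end{proof}

\begin{exmp}
When $n=5$ we have $B=\Pbb^1$. Then $X_d\subset G\times\Pbb^1\times\Pbb^1$ is the intersection of six divisors of degree $(1,d,0)$ and one of degree $(1,d,1)$.
\end{exmp}

\begin{prop}\label{Rational}
The variety $X_d$ is rational.
\end{prop}
\begin{proof}
For $N\in\Gr(6,\Lambda^2V^*)$, set $G_N=G\cap\Pbb(N^\perp)$. The generic fibre of $X_d\to B$ is the total space of a pencil of hyperplane sections of $G_N$, where $N=\langle\omega_0(t),\dots,\omega_5(t)\rangle$. It is therefore birational to $G_N$. This $N$ is a generic point over $\Q$, so it is enough to prove that the generic $G_N$ is rational over the function field of $\Gr(6,\Lambda^2V^*)$.

Fix a flag $V_5\subset V_6\subset V$ over $\Q$. Let $I$ be the variety of tuples $(U,w,\omega,N)$ where
\begin{itemize}
\item $U\in G$ is not contained in $V_6$, and the line $u=U\cap V_6$ is not contained in $V_5$,
\item $w\in\Pbb(V_5)$,
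\item $\omega\in\Pbb(\Lambda^2V^*)$ satisfies $\omega(u,V)=0$ and $\omega(w,V_6)=0$,
\item $N$ contains $\omega$, and $U\in G_N$.
\end{itemize}
These four choices exhibit $I$ as a tower of bundles. It is irreducible of dimension $10+4+10+70=94$. The varieties $I_1=\{(U,N)\mid U\in G_N\}$ and $I_2=\Pbb(V_5)\times\Gr(6,\Lambda^2V^*)$ are also irreducible of dimension $94$. We claim that $I$ maps birationally to both.

Take a general $(U,N)\in I_1$. The map $N\to(V/U)^*$ given by contraction with $u$ has a one-dimensional kernel $\omega$. This is a general skew form on $V/u$, so its restriction to $V_6/u\cong V_5$ has a one-dimensional kernel $w$. Thus $(U,N)$ has exactly one preimage in $I$.

Take a general $(w,N)\in I_2$. The five conditions $\omega(w,V_6)=0$ determine a unique $\omega\in\Pbb(N)$, and this form has rank six. Its kernel $u$ lies in $V_6=\ker\omega(w,-)$ but not in $V_5$. Contraction with $u$ maps $N$ onto a general hyperplane in $(V/u)^*$, and $U/u$ must be the annihilator of this hyperplane. Thus $(w,N)$ also has exactly one preimage.

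This proves the claim. The resulting birational map $I_1\dashrightarrow I_2$ is defined over $\Q$ and preserves $N$. So the generic $G_N$ is birational to $\Pbb^4$.
\end{proof}

\section{Subvarieties of the generic fibre}
The geometric fibre $F_{\overline\Kbb}$ contains curves of small degree. In this section we show that none of them is defined over $\Kbb$, and that the $\Kbb$-points of $F$ behave like general points.

\begin{defn}
A point $p\in P_M$ is \emph{good} if the following conditions hold over an algebraic closure of its residue field:
\begin{enumerate}
\item $P_M$ is smooth of dimension four at $p$,
\item the three quadrics of the second fundamental form at $p$ have finitely many common zeros in $\Pbb^3$,
\item $P_M$ contains no line through $p$.
\end{enumerate}
\end{defn}

Every component of $P_M$ has dimension at least four, so (1) says that the Jacobian matrix has rank at least three. It follows that goodness is an open condition on the set of pairs $(M,p)$ with $p\in P_M$. Near a good point, $P_M\cap\Tbb_p$ is cut out of $\Tbb_p$ by three equations whose initial forms are a regular sequence of quadrics. Hence
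\begin{equation}\label{Eight}
\mult_p(P_M\cap\Tbb_p)=8.
\end{equation}

\begin{prop}\label{Arith}
The fourfold $F$ has the following properties.
\begin{enumerate}
\item The degree of every $\Kbb$-surface in $F$ is divisible by $14$.
\item The degree of every $\Kbb$-curve in $F$ is divisible by $7$.
\item Every point of $F(\Kbb)$ is good.
\end{enumerate}
\end{prop}

\subsection{Specialization}
Each property can be tested on a single family of our choice.

\begin{lem}\label{Spec}
Let $\mathcal Z\to\A$ be a proper morphism defined over $\Qbar$. Suppose that there is $M'[t]\in\A(\Qbar[t])$ of degree at most $d$ such that the fibre of $\mathcal Z$ over $M'[t]$ has no $\Kbb$-point. Then the fibre over $M[t]$ has no $\Kbb$-point.
\end{lem}
\begin{proof}
The coefficients of $M[t]$ are algebraically independent. So there is a place of $\C$ with values in $\Qbar$, equal to the identity on $\Qbar$, that sends them to the coefficients of $M'[t]$. Its Gauss extension to $\Kbb$ has residue field $\Qbar(x_1,\dots,x_m)\subset\Kbb$ and sends $M[t]$ to $M'[t]$. Now apply the valuative criterion of properness.
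\end{proof}

We apply this to the relative Chow varieties of effective cycles of a given dimension and degree on $P_M$, and to the locus of points that are not good. It follows that each part of Proposition~\ref{Arith} holds for $F$ once it holds for one $P_{M'[t]}$ with $M'[t]$ linear in $t$.

\subsection{Surfaces}
Let $M\in\A^\circ(\C)$. The kernels of the forms $M(y)$ give a subbundle $\Kcal\subset V\otimes\Ocal$ of rank three on $P_M$. Let $\Qcal$ be the quotient bundle and set $q=c_2(\Qcal)$. The forms give an isomorphism $\Qcal\cong\Qcal^*(1)$. In rational cohomology this yields
\[
c_1(\Qcal)=2H\qquad\mbox{and}\qquad c_3(\Qcal)=qH-H^3.
\]

\begin{lem}\label{Gram}
We have $H^4=14$, $qH^2=28$, and $q^2=59$.
\end{lem}
\begin{proof}
These numbers are constant on $\A^\circ$, so we may take $M$ general. From $c(\Kcal)c(\Qcal)=1$ we get
\[
c_1(\Kcal)=-2H,\qquad c_2(\Kcal)=4H^2-q,\qquad c_3(\Kcal)=3qH-7H^3,
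\]
and in degree four
\begin{equation}\label{qsq}
q^2=c_4(\Qcal)+8qH^2-12H^4.
\end{equation}
The normal bundle of $P_M$ is $\Lambda^2\Kcal^*(1)\cong\Kcal(3)$, which has $c_2=19H^2-q$. A smooth hyperplane section $\Pi\subset\Pbb^6$ therefore has $c_2(\Pi)=2H^2+q$. Riemann-Roch gives
\[
7=\chi(\Ocal_\Pi(1))=\frac{14}{6}+\frac{28+qH^2}{12},
\]
so $qH^2=28$.

The bundle $\Qcal$ is generated by $V$. Thus $c_4(\Qcal)$ is the number of points $y\in P_M$ with $M(y)w=0$, for a general $w\in V$. The equation $M(y)w=0$ defines a line in $\Pbb^7$, which parametrizes a general pencil of skew forms on the six-dimensional space $V/\C w$. Three of these forms are degenerate, so $c_4(\Qcal)=3$. Now (\ref{qsq}) gives $q^2=59$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Arith}(1)]
Let $M'[t]$ parametrize a general line $\ell\subset\A$ defined over $\Qbar$, and let $\Sigma$ be a $\Kbb$-surface in $P_{M'[t]}$. Spread $\Sigma$ out over a small open set $B^\circ\subset B$. Its class in the fourth cohomology of a fibre is invariant under $\pi_1(B^\circ)$. The maps
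\[
\pi_1(B^\circ)\to\pi_1(\ell\cap\A^\circ)\to\pi_1(\A^\circ)
\]
are surjective, the first because the general fibre of $t$ is irreducible and the second by Zariski's theorem. So the class is invariant under $\pi_1(\A^\circ)$. By the global invariant cycle theorem \cite[Th\'eor\`eme 4.1.1]{Del71}, it is the restriction of a rational class on any smooth compactification of the universal family over $\A^\circ$.

One such compactification is
\[
\{([M:\lambda],y,\Kcal)\in\Pbb(\A\oplus\C)\times\Pbb^7\times\Gr(3,V)\mid \Kcal\subset\ker M(y)\},
\]
which is a projective bundle over $\Pbb^7\times\Gr(3,V)$. Since $c_1(\Qcal)=2H$ on a fibre, $[\Sigma]$ is a rational combination of $H^2$ and $q$. By Lemma~\ref{Gram}, these two classes span a lattice of discriminant $14\cdot59-28^2=42$. This number is squarefree, so the lattice has no proper integral overlattice. Thus $[\Sigma]$ is an integral combination of $H^2$ and $q$, and its degree is divisible by $14$.
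\end{proof}

\subsection{Curves and points}
For the other two parts we twist a matrix with a symmetry of order seven. Rename the coordinates on $\Pbb^7$ as $y_1,\dots,y_6,z_1,z_2,z_3$, subject to $z_1+z_2+z_3=0$. Define a skew matrix $A=(A_{ij})_{0\leq i,j\leq6}$ by
\[
A_{16}=z_1,\qquad A_{25}=z_2,\qquad A_{34}=z_3,\qquad A_{ij}=a_{ij}y_{i+j}\quad(i<j,\ i+j\neq7).
\]
Here the subscript of $y$ is read modulo $7$, and the $a_{ij}\in\Qbar$ are general.

Let $o_k$ be the coordinate point at which only $y_k$ is nonzero. The nonzero entries of $A(o_k)$ occupy three disjoint pairs of indices. So $A(o_k)$ has rank six and $o_k\notin P_A$. The line $\{y_1=\dots=y_6=0\}$ meets $P_A$ in three points $p_1,p_2,p_3$, where $z_i$ vanishes at $p_i$.

\begin{lem}\label{FixedGood}
The points $p_1,p_2,p_3\in P_A$ are good.
\end{lem}
\begin{proof}
Multiplying all indices by $2$ permutes the pairs $\{1,6\}$, $\{2,5\}$, and $\{3,4\}$ cyclically, so the computation is the same at the three points. We do it at $p_3$, in the chart $z_1=1$. The block of $A$ with indices $1,6,2,5$ is invertible there, and $P_A$ is defined by the entries of its Schur complement. Up to terms of order three, these are
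\[
A_{ij}\pm(A_{i1}A_{j6}-A_{i6}A_{j1})\pm(A_{i2}A_{j5}-A_{i5}A_{j2}),\qquad (i,j)=(0,3),(0,4),(3,4).
\]
Their linear terms are $a_{03}y_3$, $a_{04}y_4$, and $z_3$, so $P_A$ is smooth of dimension four at $p_3$. On the tangent space $y_3=y_4=z_3=0$, their quadratic terms are
\[
\alpha_1y_1y_2+\beta_1y_5^2,\qquad \alpha_2y_5y_6+\beta_2y_2^2,\qquad \alpha_3y_2y_5+\beta_3y_1y_6,
\]
where
\begin{align*}
\alpha_1&=\pm a_{01}a_{36}\pm a_{02}a_{35},&\beta_1&=\pm a_{05}a_{23},\\
\alpha_2&=\pm a_{06}a_{14}\pm a_{05}a_{24},&\beta_2&=\pm a_{02}a_{45},\\
\alpha_3&=\pm a_{36}a_{14}\pm a_{23}a_{45},&\beta_3&=\pm a_{35}a_{24}.
\end{align*}
All six coefficients are nonzero. A common zero with $y_2y_5\neq0$ would force $\alpha_1\alpha_2\alpha_3+\beta_1\beta_2\beta_3=0$. This fails for general $a_{ij}$, since $a_{01}$ occurs only in $\alpha_1$. If one of $y_2$ and $y_5$ vanishes at a common zero, then so does the other, and $y_1y_6=0$. So the only common zeros are the directions from $p_3$ towards $o_1$ and $o_6$. A line in $P_A$ through $p_3$ would have one of these directions, but neither $o_1$ nor $o_6$ lies in $P_A$.
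\end{proof}

\begin{proof}[Proof of Proposition~\ref{Arith}(2) and (3)]
Define $M'[t]$ by $M'[t]_{ij}=t^{\lfloor(i+j)/7\rfloor}A_{ij}$. It is linear in $t$. If $s^7=t$, then
\[
M'[t]_{ij}(y,z)=s^{i+j}A_{ij}(y',z),\qquad\mbox{where }y'_k=s^{-k}y_k.
\]
Thus $(y,z)\mapsto(y',z)$ is a projective equivalence from $P_{M'[t]}$ to $P_A$ over $\Kbb(s)$.

Let $\Kbb'/\Kbb$ be a finite extension of degree prime to $7$, and let $(y,z)$ be a $\Kbb'$-point of $P_{M'[t]}$. Some extension of the valuation $v$ to $\Kbb'$ has ramification index $e$ prime to $7$. Normalize it to have value group $\Z$ and extend it to $\Kbb'(s)$. A nonzero $y'_k$ then has valuation in $-ke/7+\Z$, and a nonzero $z_i$ has valuation in $\Z$. These seven cosets are distinct. Hence $(y',z)$ specializes either to some $o_k$ or to a point of the line $\{y_1=\dots=y_6=0\}$. The specialization lies in $P_A$, so it is one of $p_1,p_2,p_3$.

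Take $\Kbb'=\Kbb$. By Lemma~\ref{FixedGood} and openness, every $\Kbb$-point of $P_{M'[t]}$ is good. This proves (3).

The linear form $z_1+2z_2$ vanishes at none of the $p_i$. By the above, every closed point of the hyperplane section $P_{M'[t]}\cap\{z_1+2z_2=0\}$ has degree divisible by $7$. An irreducible $\Kbb$-curve in $P_{M'[t]}$ either meets this section properly or lies in it. In both cases its degree is the degree of a zero-cycle on the section. This proves (2).
\end{proof}

\begin{cor}\label{Linear}
Let $\Lambda\subset\Pbb^7_\Kbb$ be a linear subspace of dimension at most four. Then $\dim(F\cap\Lambda)\leq1$, and every $\Kbb$-curve in $F\cap\Lambda$ has degree $7$ or $14$.
\end{cor}
\begin{proof}
We may assume that $\dim\Lambda=4$. The set $F\cap\Lambda$ is cut out of $\Lambda$ by cubics. If its dimension were at least three, then it would contain a $\Kbb$-surface of degree at most three. If its dimension were two, then its two-dimensional part would lie in a complete intersection of two cubics, and so would have degree at most nine. Both contradict Proposition~\ref{Arith}(1). Thus $F\cap\Lambda$ is a proper intersection, of degree $14$, and we conclude by Proposition~\ref{Arith}(2).
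\end{proof}

\section{Maximal singularities}
In this section we prove that $F$ is birationally superrigid over $\Kbb$.

\begin{thm}\label{Superrigid}
Let $W\to T$ be a Mori fibre space over $\Kbb$ and let $\varphi:F\dashrightarrow W$ be a birational map over $\Kbb$. Then $T$ is a point and $\varphi$ is an isomorphism.
\end{thm}

Fix a linear system $\Mcal\subset|\nu H|$ that is defined over $\Kbb$ and has no fixed component. Let $\bfr$ be its base ideal. By Lemma~\ref{NF}, we must show that $(F,\frac1\nu\Mcal)$ has no maximal centre over $\overline\Kbb$. We work over $\overline\Kbb$, noting that a Galois conjugate of a maximal centre is again a maximal centre. Let $Z=D_1\cdot D_2$, where $D_1$ and $D_2$ are general members of $\Mcal$ defined over $\Kbb$. This cycle has degree $14\nu^2$.

\subsection{Surfaces}
Let $c=(2-\epsilon)/\nu$, where $0<\epsilon<1$ is rational.

\begin{lem}\label{NoSurface}
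No surface is a maximal centre. Moreover, let $\Pi$ be a smooth hyperplane section of $F$ that is a general member of a linear system with finite base locus. Then $\Jcal_\Pi:=\Jcal((\bfr\Ocal_\Pi)^c)$ defines a finite scheme, and the map
\begin{equation}\label{Onto}
H^0(\Ocal_\Pi(2))\to H^0\big((\Ocal_\Pi/\Jcal_\Pi)(2)\big)
\end{equation}
is surjective.
\end{lem}
\begin{proof}
The conjugates of an irreducible surface $\Sigma$ all have the same coefficient $e$ in $Z$. Their union has degree at least $14$ by Proposition~\ref{Arith}(1). Hence $e\leq\nu^2<4/c^2$. By (S1), $\Sigma$ is not a maximal centre and $\Jcal(\bfr^c)$ does not vanish on it. So the zero locus of $\Jcal(\bfr^c)$ has dimension at most one, and that of $\Jcal_\Pi$ is finite by (S4). Since $K_\Pi=0$ and $2H-c\nu H$ is ample, (S3) gives $H^1(\Jcal_\Pi(2))=0$.
\end{proof}

\subsection{Curves}
The source of (\ref{Onto}) has dimension $28$, and a curve of degree at least seven uses up all of it.

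\begin{lem}\label{NoCurve}
No curve is a maximal centre.
\end{lem}
\begin{proof}
Suppose that some curve is a maximal centre. The union $C$ of its conjugates has degree at least seven by Proposition~\ref{Arith}(2). Let $\Pi$ be a general hyperplane section, and choose seven points $q_1,\dots,q_7\in C\cap\Pi$. Restricting a log resolution to $\Pi$, we see that each $q_i$ is the centre of a maximal singularity $E_i$ of $(\Pi,\frac1\nu\Mcal|_\Pi)$.

Choose $\epsilon$ so small that $c\,b(E_i)\geq2a(E_i)$ for all $i$. By (\ref{MultIdeal}), every germ $f\in\Jcal_\Pi$ at $q_i$ satisfies $\ord_{E_i}(f)\geq a(E_i)>0$. If $f$ belonged to a system of local coordinates $f,g,h$, then we would have
\[
a(E_i)+1\geq\ord_{E_i}(fgh)\geq a(E_i)+2.
\]
Hence $\Jcal_\Pi\subset\mfr_{q_i}^2$. By (\ref{Onto}), the map
\[
H^0(\Ocal_\Pi(2))\to\bigoplus_{i=1}^7\Ocal_{\Pi,q_i}/\mfr_{q_i}^2
\]
is surjective. Both sides have dimension $28$, so it is also injective. The square of a linear form vanishing at all $q_i$ would lie in its kernel. Therefore the seven points span $\Pbb^6$.

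It follows that the quadrics through $q_1,\dots,q_7$ have no other common zero. A general one meets the one-cycle $Z\cdot\Pi$ properly. By (S2) we obtain
\[
28\nu^2\geq\sum_{i=1}^7\mult_{q_i}(Z\cdot\Pi)>7\cdot4\nu^2,
\]
a contradiction.
\end{proof}

\subsection{Points}
We first treat points that have more than one conjugate.

\begin{lem}\label{NoOrbit}
A point that is a maximal centre is defined over $\Kbb$.
\end{lem}
\begin{proof}
Let $q_1,\dots,q_N$ be the conjugates of the point, and suppose that $N\geq2$. We claim that the line through any two of them lies in $F$.

Suppose that the line through $q_1$ and $q_2$ does not. It then meets $F$ in a finite set, and a general hyperplane containing it cuts out a smooth section $\Pi$. By (S5), the pair $(\Pi,\frac1\nu\Mcal|_\Pi)$ is not log canonical at $q_1$ and at $q_2$. Its non-log-canonical locus lies in the zero locus of $\Jcal_\Pi$, which is finite. So for $i=1,2$ there is a divisor $E_i$ over $\Pi$ with centre $q_i$ and $b(E_i)>\nu(a(E_i)+1)$. For small $\epsilon$, (\ref{MultIdeal}) gives
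\[
\ord_{E_i}(\Jcal_\Pi)\geq2(a(E_i)+1)-a(E_i)=a(E_i)+2.
\]
Thus $\Jcal_\Pi$ has log canonical threshold less than one at both points. By Lemma~\ref{Fifteen}, its colength is at least $30$. This contradicts the surjectivity of (\ref{Onto}) and proves the claim.

Let $\Lambda$ be the span of $q_1,\dots,q_N$. It is defined over $\Kbb$, and it lies in $\Tbb_{q_1}$ by the claim. By Corollary~\ref{Linear}, $F\cap\Lambda$ contains no plane, and the union $C$ of the lines $\overline{q_iq_j}$ has degree $7$ or $14$. In particular, the points are not all collinear. If three of them were collinear, then together with a point off their line they would give four coplanar lines in $C$. The plane of these lines would lie in $F$, because $F$ is cut out by cubics. So no three of the points are collinear, and $\deg C=\binom N2$. But $\binom N2$ is never $7$ or $14$.
\end{proof}

\begin{lem}\label{NoPoint}
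No point $p\in F(\Kbb)$ is a maximal centre.
\end{lem}
\begin{proof}
We first show that every irreducible $\Kbb$-curve $C\subset F$ through $p$ satisfies
\begin{equation}\label{Ratio}
\mult_pC\leq\tfrac47\deg C.
\end{equation}
Let $D$ be the section of $F$ by a general $\Kbb$-hyperplane containing $\Tbb_p$. It is singular at $p$. If $C\not\subset\Tbb_p$, then $D$ meets $C$ properly, and $2\mult_pC\leq\deg C$.

Suppose that $C\subset\Tbb_p$. Then $\deg C$ is $7$ or $14$ by Corollary~\ref{Linear}, and $p$ is good by Proposition~\ref{Arith}(3). If $\deg C=14$, then (\ref{Ratio}) follows from (\ref{Eight}). If $\deg C=7$, then $C$ is either geometrically irreducible or a union of seven conjugate lines through $p$. The second case is excluded because $p$ is good. In the first case, assume that $\mult_pC\geq5$. Projection from $p$ maps $C$ onto a line or a conic, so the cone over $C$ with vertex $p$ is a geometrically irreducible $\Kbb$-surface of degree at most two. Since $\deg C>6$, every cubic containing $C$ contains this cone. Hence the cone lies in $F$, contrary to Proposition~\ref{Arith}(1). This proves (\ref{Ratio}).

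By Corollary~\ref{Linear}, a general $D$ as above contains no component of $Z$. So $Z\cdot D$ is an effective one-cycle of degree $14\nu^2$ defined over $\Kbb$. By (\ref{Ratio}),
\[
2\mult_pZ\leq\mult_p(Z\cdot D)\leq8\nu^2.
\]
By (S2), $p$ is not a maximal centre.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Superrigid}]
Lemmas~\ref{NoSurface}--\ref{NoPoint} exclude all maximal centres, so Lemma~\ref{NF} applies.
\end{proof}

\section{Mori fibre spaces birational to $Y_d$}
We now return to the complex variety $Y_d$. The remaining task is to exclude links whose base has smaller dimension than $B$.

\subsection{Fields of definition}
We measure the variation of the fibres by a transcendence degree.

\begin{lem}\label{Field}
Let $k\subset\C$ be an algebraically closed subfield and let $W\to T$ be a projective morphism of varieties defined over $k$. Suppose that there is a nonconstant rational function $\tau$ on $T_\C$ such that $W_b\cong P_{M[\tau(b)]}$ for all $b$ in a dense open subset of $T(\C)$. Then $\trdeg k\geq d+1$.
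\end{lem}
\begin{proof}
Let $\Hcal$ be the closure of the image of $\A^\circ$ in the Hilbert scheme of $\Pbb^7$. By the uniqueness of the minimal resolution (\ref{BE}), the subscheme $P_M$ determines $M$ up to the action of $\mathrm{GL}_7\times\mathrm{GL}_7$. Hence $\dim\Hcal\geq168-98=70$. The group $\mathrm{PGL}_8$ acts on $\Hcal$ and has dimension $63$. By Rosenlicht's theorem there are two algebraically independent invariant rational functions on $\Hcal$, defined over $\Qbar$. They give a dominant invariant morphism $j$ from an invariant open subset of $\Hcal$ to the affine plane.

The matrices $M[0],M[1],\dots,M[d]$ have algebraically independent coordinates. So the points $j(P_{M[i]})$ for $0\leq i\leq d$ are defined, and their $2(d+1)$ coordinates are algebraically independent. They lie on the irreducible plane curve $\Gamma$ that is the closure of the image of $\lambda\mapsto j(P_{M[\lambda]})$.

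For general $b\in T(k)$, the fibre $W_b$ and its anticanonical embedding are defined over $k$. This embedding is projectively equivalent to $P_{M[\tau(b)]}$, so $j(P_{M[\tau(b)]})$ has coordinates in $k$. Since $T(k)$ is Zariski dense and $\tau$ is nonconstant, $\Gamma$ has infinitely many $k$-points. Thus $\Gamma$ is defined over $k$. Adjoining the coordinates of a point of $\Gamma$ raises the transcendence degree by at most one. We conclude that $2(d+1)\leq\trdeg k+(d+1)$.
\end{proof}

\subsection{The base of a link}
Consider a complex Mori fibre space $W\to T$ together with a birational map $Y_d\dashrightarrow W$. We call it \emph{standard} if this map induces a birational map $B\dashrightarrow T$ and an isomorphism from $F$ to the generic fibre of $W\to T$. In that case we regard $t$ as a rational function on $T$, and $W_b\cong P_{M[t(b)]}$ for general $b\in T$.

\begin{prop}\label{Link}
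Suppose that $d\geq d_n$. Let $W\to T$ be standard, and consider a link from $W\to T$ to $W'\to T'$ with base $R$. Then $T\to R$ is birational and $W'\to T'$ is standard.
\end{prop}
\begin{proof}
Suppose that $\dim R<\dim T$.  Let $Z$ be as in Theorem~\ref{Sarkisov}, and let $Z_r\dashrightarrow W_r\to T_r$ be the fibres over a general point $r\in R$. The variety $Z_r$ is terminal, and $-K_{Z_r}$ is nef and big, hence semiample. Let $\Delta_Z$ be $1/l$ times a general member of $|-lK_{Z_r}|$, for $l$ large and divisible. Then $(Z_r,\Delta_Z)$ is $\frac12$-log canonical.

The inverse of $Z_r\dashrightarrow W_r$ contracts no divisor. So the pushforward $\Delta$ of $\Delta_Z$ is big and $K_{W_r}+\Delta\sim_\Q0$. By the negativity lemma the two pairs have the same discrepancies. Thus $W_r$ is one of the varieties in Theorem~\ref{BAB}. It is therefore defined over an algebraically closed field $k\subset\C$ with $\trdeg k\leq d_n$.

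The variety $W_r$ is of Fano type. Hence $H^1(\Ocal_{W_r})=0$, and $W_r$ is rationally connected \cite{Zha06}. By the first property, every line bundle on $W_r$ is defined over $k$. The contraction $W_r\to T_r$ is given by the section ring of a line bundle, so it is also defined over $k$. By the second property, $T_r$ is uniruled. The subvarieties $T_r$ cover a dense subset of $T$, whereas a general fibre of $t$ is not uniruled. So $t$ is not constant on a general $T_r$. Lemma~\ref{Field} now gives $d+1\leq\trdeg k\leq d_n$, a contradiction.

Thus $T\to R$ is birational, and the function field of $R$ is $\Kbb$. Over the generic point of $R$, the morphism $W'\to T'$ is a Mori fibre space over $\Kbb$ that is birational to $F$. By Theorem~\ref{Superrigid}, $W'\to T'$ is standard.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Parts (1) and (2) are Propositions~\ref{Equiv} and \ref{Rational}. For part (3), run the minimal model program for $Y_d$ over $B$ \cite{BCHM10}. The general fibre is uniruled, so the program ends with a Mori fibre space over $B$. This is standard by Theorem~\ref{Superrigid}. By Theorem~\ref{Sarkisov}, any birational map from it to another Mori fibre space factors into links and isomorphisms. By Proposition~\ref{Link} and induction, every Mori fibre space in the factorization is standard.
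\end{proof}

\begin{proof}[Proof of Corollary~\ref{MainCor}]
If $Y_d$ were ruled, then it would be birational to a Mori fibre space $\Pbb^1\times T\to T$ with $T$ smooth and projective. This is not standard, which proves (1).

Next suppose that $Y_d$ is birational to a variety defined over an algebraically closed field $k\subset\C$. Take a smooth projective model over $k$. It is uniruled, and it has $H^1(\Ocal)=0$ because it is birational to a Fano fibration over a rational base. Hence all of its divisor classes are defined over $k$, and so are the steps of a minimal model program. The program ends with a Mori fibre space defined over $k$, which is standard by Theorem~\ref{Main}. Lemma~\ref{Field} gives
\[
\trdeg k\geq d+1.
\]
A Fano $n$-fold with canonical singularities is one of the varieties in Theorem~\ref{BAB}, so it is defined over a field of transcendence degree at most $d_n\leq d$. This proves (2). The members of any bounded family are defined over fields of bounded transcendence degree, which proves (3).
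\end{proof}

\end{document}
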